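# Open Level Lines of Quasiperiodic Functions on the Plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Novikov's problem on the level lines of a quasiperiodic function on the plane, for any number $N$ of quasiperiods. We show that if unbounded level lines occur on two different levels, then all level lines lie in straight strips of one width and one direction. This direction is cut out by an integer vector, which is stable under perturbation in the totally irrational case. Thus chaotic level lines occur on at most one level. It follows that for every $N$, on all but countably many levels, the level lines are stably bounded or stably confined to strips for an open set of directions of full measure. Results of this kind were known for $N=3$ and, in part, for $N=4$.

The level lines of a doubly periodic function on the plane are easy to describe, because they descend to a torus. A nonsingular one is either closed or stays a bounded distance from a straight line. Novikov [N1] asked what happens for the restriction of a periodic function on $\mathbb R^3$ to an irrational plane. These level lines are the semiclassical orbits of an electron in a metal in a magnetic field, and their shape governs the conductivity. He later posed the problem for any number of quasiperiods [N2].

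For three quasiperiods the answer is due to Zorich and Dynnikov. Unbounded level lines are confined to straight strips, except possibly on a single level, where they may wander chaotically. The proofs rest on the topology of foliated surfaces in the three-torus, and much less is known in higher dimensions.

In this article we prove the same dichotomy for every number of quasiperiods. The method comes from Franks' work [F] on rotation sets of area preserving torus homeomorphisms. He closes recurrent orbit segments into $\varepsilon$-chains with integer displacements. He then concatenates integer translates of these chains, with multiplicities prescribed by a linear relation, and finishes with plane topology. In our setting the lattice preserves the plane only up to a small transverse error. We choose the multiplicities so that these errors cancel.

## §1 Background and Definitions

Let $N\ge3$, and let $F:\mathbb R^N\to\mathbb R$ be continuous and $\mathbb Z^N$-periodic. Let $\Pi\subset\mathbb R^N$ be a two dimensional linear subspace, called a *direction*. A *$\Pi$-plane* is a translate of $\Pi$, and a *$\Pi$-set* is a subset of a $\Pi$-plane. The restrictions of $F$ to $\Pi$-planes are the quasiperiodic functions we consider.

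We write $P$ for the orthogonal projection onto $\Pi^\perp$, and put
$$\omega(r)=\max\{|F(x)-F(y)|:\ |x-y|\le r\}.$$
A subspace is *rational* if it is spanned by integer vectors.

**(1.1) Definition.** *The direction $\Pi$ is* dense *if $\Pi+\mathbb Z^N$ is dense in $\mathbb R^N$. It is* totally irrational *if it meets every rational subspace of codimension two only in $0$.*

Density means that no nonzero integer vector is orthogonal to $\Pi$. Every quasiperiodic function can be presented with $\Pi$ dense. Totally irrational directions are dense in this sense, and they have full measure in the Grassmannian.

A *level line* is a connected component of a set $\{F=c\}$ in a $\Pi$-plane. It is *open* if it is unbounded. When $F$ is $C^1$, it is *nonsingular* if it contains no critical point of the restriction of $F$ to that plane. A subset of a strip *runs through* the strip if it is unbounded towards both ends.

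**(1.2) Definition.** *Let $c_+=c_+(F,\Pi)$ be the supremum of the numbers $c$ such that $\{F\ge c\}$ contains connected $\Pi$-sets of arbitrarily large diameter. Let $c_-=-c_+(-F,\Pi)$.*

On a level outside $[c_-,c_+]$ the level lines have bounded diameter. In particular, open level lines on two different levels force $c_-<c_+$. We always have $c_-\le c_+$, because if two open sets cover a square, one of them contains a path joining opposite sides.

The following is the state of the problem for $N=3$; see [Z], [D1], [D2].

**(1.3) Theorem.** *Let $N=3$, let $F$ be smooth and in general position, and let $\Pi$ be totally irrational. If $c_-<c_+$, then the nonsingular open level lines run through straight strips parallel to $\Pi\cap m^\perp$, where $m$ is an integer vector which is locally constant in $\Pi$.*

Dynnikov also constructed examples with $c_-=c_+$ whose open level lines lie in no strip. Such lines are called *chaotic*.

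For $N=4$, Novikov [N2] and Dynnikov and Novikov [DN] proved stable confinement to strips for an open dense set of smooth functions, each with an open dense set of directions. Their directions are close to rational ones. For general $N$, it is shown in [DMN] that the levels carrying open lines form an interval or a point. Maltsev [M1], [M2] showed that this interval is a point for certain classes of symmetric functions.

As far as we know, it has remained open for every $N\ge4$ whether chaotic lines can occur when $c_-<c_+$, and whether they are exceptional in the sense of measure. Our main result settles the first question. It needs no smoothness or general position.

**Theorem.** *Suppose $\Pi$ is dense and $c_-<c_+$. Then there are a nonzero $m\in\mathbb Z^N$ and $W>0$ such that every level line, on every level and in every $\Pi$-plane, lies in a strip of width $W$ parallel to $\Pi\cap m^\perp$. If $\Pi$ is totally irrational, the same $m$ and $W$ serve for all nearby $F$ and $\Pi$.*

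A fuller statement is (2.2). We deduce in (2.3) that on all but countably many levels the chaotic directions have measure zero. This extends Novikov's conjecture on generic integrability, in its form for a fixed level, to every $N$. We also treat almost periodic functions in (2.4), and bound the size of the bounded level lines in (2.7).

We do not decide whether the set of directions with $c_-=c_+$ has measure zero, all levels being taken together. To our knowledge this is open in general even for $N=3$. Nor do we extend to $N\ge5$ the statement of [DN] that generically all levels are stable at once.

The following takes the place of an $\varepsilon$-chain.

**(1.4) Definition.** *A $(c,\varepsilon)$-*link *at $x\in\mathbb R^N$ with* displacement *$v\in\mathbb Z^N$ is a path $\gamma$ from $x$ to $x+v$ such that $F>c$ on $\gamma$ and $\operatorname{diam}P(\gamma)<\varepsilon$.*

Integer translates and reversals of links are links. A link for $\Pi$ is also a link for all nearby directions.

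**(1.5) Definition.** *A* rail *with direction $e$, where $e$ is a unit vector, is a path $\Gamma:\mathbb R\to\mathbb R^N$ which lies in a plane, stays a bounded distance from a line parallel to $e$, and satisfies $\langle\Gamma(t),e\rangle\to\pm\infty$ as $t\to\pm\infty$.*

We need two facts from plane topology. The first is a consequence of the Jordan curve theorem, and the second can be found in [Ne, Chapter V].

**(1.6) Lemma.** *(i) A rail contained in a strip meets every connected subset of its plane which has points on both sides of the strip. In particular, two rails in one plane with nonparallel directions intersect.*

*(ii) If a closed subset of the plane separates two points, then so does one of its components.*

## §2 Proof of the Main Theorem

Everything will follow from the next proposition. It says that a large connected set can be straightened at an arbitrarily small cost in the value of $F$. Functions are given the uniform topology.

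**(2.1) Proposition.** *(i) Suppose $\Pi$ is dense and $c<c_+$. Then there are a rational subspace $E$ with $E\cap\Pi\ne0$, a number $R$, and a neighborhood of $(F,\Pi)$ with the following property. For every $(F',\Pi')$ in the neighborhood, every unit vector $e\in E\cap\Pi'$ and every $a\in\mathbb R^N$, the plane $a+\Pi'$ contains a rail with direction $e$, within distance $R$ of the line $a+\mathbb Re$, on which $F'>c$.*

*(ii) Suppose $C$ is an unbounded connected $\Pi$-set and $c<\inf_C F$. Then $C$ is contained in a connected $\Pi$-set which contains a rail and on which $F>c$.*

We first derive the main result from it.

**(2.2) Theorem.** *Suppose $\Pi$ is dense and $c_-<c_+$. Then there are $W>0$ and a nonzero $m\in\mathbb Z^N$ such that the following hold for the line $L=\Pi\cap m^\perp$.*

*(a) Every level line lies in a strip of width $W$ parallel to $L$.*

*(b) If $c_-<d<c_+$, every $\Pi$-plane contains a level line of level $d$ which runs through its strip.*

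*(c) If $F$ is $C^1$, then in each $\Pi$-plane, outside a countable set of levels, every nonsingular open level line runs through its strip.*

*(d) If $\Pi$ is totally irrational, then $m$ is unique up to a scalar. For all $(F',\Pi')$ near $(F,\Pi)$ we have $c_-<c_+$, and (a) holds with the same $W$ and with $L=\Pi'\cap m^\perp$.*

*Proof.* Fix $c_-<b<c<c_+$. Apply (2.1)(i) to $F$ and $c$, and to $-F$ and $-b$. We get subspaces $E^+$ and $E^-$, and we may take the same $R$ for both.

For any unit vectors $e^\pm\in E^\pm\cap\Pi$, the plane $\Pi$ contains a rail with direction $e^+$ on which $F>c$, and a rail with direction $e^-$ on which $F<b$. These rails are disjoint, so $e^+$ and $e^-$ are parallel by (1.6). Hence $E^+\cap\Pi=E^-\cap\Pi$ is a line $L$. Since $E^+$ is rational and does not contain $\Pi$, some integer vector $m$ is orthogonal to $E^+$ and not to $\Pi$. Then $L=\Pi\cap m^\perp$.

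(a) Let $C$ be a level line and $z\in C$. Let $u\in\Pi$ be a unit normal to $L$. The level of $C$ is at most $c$ or at least $b$, so $C$ misses all the rails of one of our two families. Applying (2.1)(i) with $a=z\pm(R+1)u$, we find a rail of that family in each of the strips
$$\{y\in z+\Pi:\ 1\le\pm\langle y-z,u\rangle\le2R+1\}.$$
By (1.6), $|\langle y-z,u\rangle|\le2R+1$ on $C$. So we may take $W=4R+2$.

(b) By (2.1)(i), the given plane contains a rail on which $F>d$ and a rail on which $F<d$. The set $\{F=d\}$ separates them, and by (1.6) so does some level line $C$. If $C$ did not run through its strip, it would lie in a half-strip. The complement of a half-strip is connected and meets every rail in the plane, so $C$ could not separate the two rails.

(c) Fix a $\Pi$-plane and a countable dense subset $S$ of it. For $q\in S$, let $\beta(q)$ be the supremum of the numbers $t$ such that $q$ belongs to an unbounded connected subset of this plane on which $F\ge t$.

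Let $C$ be a nonsingular open level line of level $d$ which does not run through its strip. It is a properly embedded line lying in a half-strip. So one of its two complementary domains, say $D$, lies in that half-strip. Suppose that $F>d$ just inside $D$ along $C$. Then some $q\in S\cap D$ is joined to $C$ by a path on which $F\ge d$, and hence $\beta(q)\ge d$.

If $\beta(q)>d$, then by (2.1)(ii) there is a connected subset of the plane, containing $q$ and a rail, on which $F>d$. It misses $C$, so it lies in $D$. This is impossible, since a half-strip contains no rail. Thus $d=\beta(q)$, which leaves countably many possibilities for $d$. If $F<d$ just inside $D$, we argue with $-F$.

(d) The rational subspaces $E^+$, $E^-$ and $E^+\cap E^-$ contain $L$, so each has codimension at most one. Neither $E^+$ nor $E^-$ contains $\Pi$. Therefore $E^+=E^-=m^\perp$. The line $L$ is determined by (a) and (b), and total irrationality shows that it lies in only one rational hyperplane. This gives the uniqueness of $m$.

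For $\Pi'$ near $\Pi$, the intersection $\Pi'\cap m^\perp$ is a line. For $(F',\Pi')$ near $(F,\Pi)$, (2.1)(i) supplies both families of rails parallel to this line, with the same $R$. So $c_-\le b<c\le c_+$ for the new pair, and the proof of (a) applies unchanged. ∎

**(2.3) Corollary.** *Let $F$ be continuous. For every $c$ outside a countable set there is an open set of directions of full measure, each point of which has a neighborhood where one of the following holds: the level lines of level $c$ have uniformly bounded diameter, or (2.2)(a) holds with fixed $m$ and $W$.*

*Proof.* Suppose first that $c>c_+(F,\Pi)$. Choose $\eta>0$ with $c-2\eta>c_+$, and $D$ such that connected $\Pi$-sets in $\{F\ge c-2\eta\}$ have diameter less than $D$. Choose $\theta\le1/2$ with $\omega(2\theta D)\le\eta$. Let $\Pi'$ be so close to $\Pi$ that $|Pv|\le\theta|v|$ for $v\in\Pi'$.

Suppose a connected $\Pi'$-set in $\{F\ge c\}$ had diameter greater than $4D$. In a small neighborhood of it we could find a $\Pi'$-path on which $F>c-\eta$, going from a point $z$ to the boundary of the ball $B(z,2D)$ inside that ball. Its orthogonal projection to $z+\Pi$ would have diameter at least $D$ and lie in $\{F\ge c-2\eta\}$. This contradicts the choice of $D$.

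Thus the first alternative holds near $\Pi$, and $c_+$ is upper semicontinuous in $\Pi$. The same argument applies to $c<c_-$ and shows that $c_-$ is lower semicontinuous.

By this and (2.2)(d), one of the alternatives holds near each totally irrational $\Pi$, unless $c_-(F,\Pi)=c_+(F,\Pi)=c$. For different values of $c$ these exceptional directions form disjoint Borel sets. Only countably many of those sets can have positive measure. ∎

**(2.4) Corollary.** *Let $f:\mathbb R^2\to\mathbb R$ be a uniform limit of trigonometric polynomials with arbitrary real frequencies. If $f$ has open level lines on two levels, then all its level lines lie in strips of one width and one direction. If $f$ is invariant under a rotation whose angle is not a multiple of $\pi$, it has open level lines on at most one level.*

*Proof.* Let $d_1<d_2$ be two levels with open lines, and put $\eta=(d_2-d_1)/8$. Choose a real trigonometric polynomial $g$ with $|f-g|<\eta$. Let $\xi_1,\dots,\xi_N$, with $N\ge3$, be rationally independent vectors which span $\mathbb R^2$ and generate a group containing the frequencies of $g$. Then $g=F\circ\iota$, where $F$ is periodic and $\iota(x)=(\langle\xi_j,x\rangle)_j$. The direction $\Pi=\iota(\mathbb R^2)$ is dense.

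We have $c_-\le d_1+\eta$ and $c_+\ge d_2-\eta$. Take $b=d_1+2\eta$ and $c=d_2-2\eta$ in the proof of (2.2). Then $f>(d_1+d_2)/2$ on one family of rails, and $f<(d_1+d_2)/2$ on the other. Every level line of $f$ misses one family, so it is confined as before.

A rotational symmetry as in the statement would carry a rail of the first family to a nonparallel rail on which $f>(d_1+d_2)/2$. This rail would meet the second family, which is impossible. ∎

The proof of (2.1) rests on two lemmas. The first produces links, and the second concatenates them.

**(2.5) Lemma.** *Let $\mathcal C$ be a family of connected $\Pi$-sets in $\{F\ge c''\}$ whose diameters have no finite upper bound. (A single unbounded set is allowed.) Let $\delta>0$ and $c'<c''-\omega(\delta)$. Then there is a point $x$ within distance $\delta$ of a member of $\mathcal C$, and there are $(c',3\delta)$-links at $x$, whose displacements are linearly independent and span a subspace $E$ with $E\cap\Pi\ne0$.*

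*Proof.* Choose $x_1,\dots,x_M$ so that the open balls $B(x_j+n,\delta)$, $n\in\mathbb Z^N$, cover $\mathbb R^N$. Discard those $j$ for which none of these balls meets a member of $\mathcal C$. Let $S_j$ be the set of displacements of $(c',3\delta)$-links at $x_j$, and let $E_j$ be its span.

Suppose $E_j\cap\Pi=0$ for every remaining $j$. Then $P$ is injective on $E_j$. Since $S_j$ consists of integer vectors $v\in E_j$ with $|Pv|<3\delta$, it is finite.

Let $C\in\mathcal C$ meet both $B(x_j+n,\delta)$ and $B(x_j+n',\delta)$. The open $\delta$-neighborhood of $C$ in $\mathbb R^N$ is path connected and contains both centers. On it $F>c'$, and its image under $P$ has diameter at most $2\delta$. Hence $n'-n\in S_j$.

It follows that $C$ meets at most $\sum_j\#S_j$ of the balls. Being connected, it has diameter at most $2\delta\sum_j\#S_j$. This contradicts the hypothesis on $\mathcal C$.

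So some $E_j$ meets $\Pi$ nontrivially. Choose a basis of it from $S_j$, and let $x$ be a suitable integer translate of $x_j$. ∎

**(2.6) Lemma.** *Let $\gamma_1,\dots,\gamma_k$ be $(c',\varepsilon)$-links at $x$ with linearly independent displacements $v_1,\dots,v_k$. Let $e\in\Pi$ be a unit vector in their span. Let $Q$ be a $\Pi$-plane at distance at most $\varepsilon$ from $x$, and let $\bar x$ be the orthogonal projection of $x$ to $Q$. Then $Q$ contains a rail through $\bar x$ with direction $e$ on which*
$$F>c'-\omega\big((N+2)\varepsilon\big).$$
*This rail lies within distance $w=\sum_i|v_i|+\max_i\operatorname{diam}\gamma_i$ of the line $\bar x+\mathbb Re$.*

*Proof.* Write $e=\sum\alpha_iv_i$. As $t$ increases from $0$, follow the integer vector $(\lfloor t\alpha_1\rfloor,\dots,\lfloor t\alpha_k\rfloor)$. When several coordinates change at once, change them one at a time. Continue the resulting sequence to negative indices by symmetry about $0$.

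Taking these integers as coefficients of the $v_i$, we obtain points $z_l\in\mathbb Z^N$, $l\in\mathbb Z$, with $z_0=0$. Each difference $z_{l+1}-z_l$ is one of the vectors $\pm v_i$, and
$$z_l=t_le+\sum_i\theta_{l,i}v_i,\qquad|\theta_{l,i}|\le1,$$
where $t_l\to\pm\infty$ as $l\to\pm\infty$. Since $Pe=0$ and $|Pv_i|<\varepsilon$, this gives
$$|Pz_l|\le N\varepsilon\quad\text{for all }l.$$
So the transverse errors do not accumulate, however many links are used.

Join $x+z_l$ to $x+z_{l+1}$ by an integer translate of the appropriate $\gamma_i$ or of its reverse. On the concatenated path we have $F>c'$. The path stays within $w$ of $x+\mathbb Re$, and within $(N+2)\varepsilon$ of $Q$. Its orthogonal projection to $Q$ is the required rail. ∎

*Proof of (2.1).* (i) Choose $c<c'<c''<c_+$. Choose $\delta>0$ so that, with $\varepsilon=3\delta$,
$$\omega(\delta)<c''-c',\qquad\omega\big((N+2)\varepsilon\big)<c'-c.$$
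By the definition of $c_+$ and (2.5), there are $(c',\varepsilon)$-links at a point $x$ whose independent displacements span a subspace $E$ with $E\cap\Pi\ne0$. They remain links for all $\Pi'$ near $\Pi$.

Since $\Pi$ is dense and the torus is compact, there is $\rho$ such that every point of $\mathbb R^N$ is within $\varepsilon/2$ of $(\Pi\cap B(0,\rho))+\mathbb Z^N$. Take $\Pi'$ so near $\Pi$ that $\Pi\cap B(0,\rho)$ lies within $\varepsilon/2$ of $\Pi'$. Then for every $a$ there is $n\in\mathbb Z^N$ with
$$|x+n-a|\le\rho+\varepsilon,\qquad\operatorname{dist}(x+n,\,a+\Pi')\le\varepsilon.$$

Apply (2.6) to the direction $\Pi'$, the links translated by $n$, and the plane $Q=a+\Pi'$. We get a rail within distance $R=w+\rho+\varepsilon$ of $a+\mathbb Re$. On it $F$ exceeds the constant $c'-\omega((N+2)\varepsilon)$, which is greater than $c$. So $F'>c$ there for all $F'$ close enough to $F$.

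(ii) Put $c''=\inf_CF$, and choose $c'$ and $\delta$ as above. Apply (2.5) to the family $\{C\}$, and then (2.6) with $Q$ the plane containing $C$. We get a rail on which $F>c$, passing through a point $\bar x$ within $\delta$ of $C$. On a segment of length at most $\delta$ from $\bar x$ to $C$ we have $F\ge c''-\omega(\delta)>c$. The union of $C$, this segment and the rail is the desired set. ∎

The same lemmas limit the growth of the bounded level lines as the level approaches $[c_-,c_+]$. Bounds of this kind for some symmetric functions appear in [M1].

**(2.7) Theorem.** *For almost every $\Pi$ there is $\nu$ with the following property. For each Lipschitz $F$ there is $K$ such that level lines of level $c\notin[c_-,c_+]$ have diameter at most $K\operatorname{dist}(c,[c_-,c_+])^{-\nu}$.*

*Proof.* We first impose a Diophantine condition. For a subspace $E$ of codimension at least two, the directions making an angle less than $\theta$ with $E$ have measure $O(\theta^a)$ for some $a>0$, uniformly in $E$. There are $O(H^{N^2})$ subspaces spanned by integer vectors of length at most $H$. By the Borel–Cantelli lemma, for almost every $\Pi$ there are $\kappa>0$ and $\tau\ge1$ such that
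$$|Pv|\ge\kappa H^{-\tau}|v|\qquad(v\in E)\tag{$*$}$$
whenever $H\ge1$ and $E$ has codimension at least two and is so spanned.

By symmetry we may assume $c_+<c\le\max F$. Let $\lambda>0$ be a Lipschitz constant for $F$, and put
$$\delta=\min\Big\{1,\ \frac{c-c_+}{(2N+9)\lambda}\Big\}.$$
Any two points of a level line of level $c$ are joined by a $\Pi$-path $\gamma$ on which $F\ge c-\lambda\delta$. We must bound the distance that $\gamma$ travels from its initial point $x$. Cover $\mathbb R^N$ by balls $B(x_j+n,\delta)$ as in (2.5), using $O(\delta^{-N})$ indices $j$.

Call $v\in\mathbb Z^N$ a *return* if $\gamma$ meets one of these balls $B$ at a point $y$ and meets $B+v$ at a point $y'$. Then $|Pv|<2\delta$. Follow $\gamma$ from $x$ to $y'$, take the segment to $y+v$, and follow $\gamma+v$ backwards to $x+v$. This is a $(c-4\lambda\delta,2\delta)$-link at $x$ with displacement $v$.

If the span of the returns met $\Pi$ nontrivially, (2.6) would give a rail on which $F>c-(2N+8)\lambda\delta$. This constant exceeds $c_+$, which is impossible. So the span has codimension at least two.

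Let $E(H)$ be the span of the returns of length at most $H$. By $(*)$, each return in $E(H)$ has length at most $2H^\tau/\kappa$, so there are $O(H^{N\tau})$ of them. An initial piece of $\gamma$ whose returns all lie in $E(H)$ therefore meets $O(\delta^{-N}H^{N\tau})$ balls. Its diameter is less than $D(H)=K_1\delta^{-N}H^{N\tau}$, where $K_1\ge1$ depends only on $N$ and $\kappa$.

Consequently, either $\gamma$ stays within $D(H)$ of $x$, or its initial piece up to the first exit from $B(x,D(H))$ has a return outside $E(H)$. In the second case $E(2D(H)+2)$ is strictly larger than $E(H)$.

Start with $H=1$ and repeatedly replace $H$ by $2D(H)+2$. The dimension of $E(H)$ can increase at most $N-2$ times. So $\gamma$ stays within $K_2\delta^{-\nu}$ of $x$, where $\nu$ depends only on $N$ and $\tau$. ∎
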